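\documentclass[11pt,letterpaper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{enumitem}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[ruled,vlined,linesnumbered]{algorithm2e}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\tO}{\tilde{O}}
\newcommand{\dd}{\mathinner{.\,.}}
\newcommand{\rev}[1]{\overline{#1}}
\newcommand{\dyck}{\mathsf{dyck}}
\newcommand{\del}{\mathsf{del}}
\newcommand{\ed}{\mathsf{ed}}
\newcommand{\est}{\mathsf{est}}
\newcommand{\E}{\mathbb{E}}

\title{A Simpler Constant-Factor Approximation Algorithm\\for Dyck Edit Distance}
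\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Dyck edit distance of a sequence of $n$ parentheses is the least number of insertions, deletions, and substitutions after which the sequence is correctly nested. Das, Kociumaka, and Saha (ICALP'22) showed that, for any number of parenthesis types, it can be approximated within a constant factor in $\tO(n^{1.971})$ time. Their proof rebuilds the windowing machinery of string edit distance for parenthesis sequences, and it uses two further approximation algorithms as subroutines.

We give a short, self-contained proof of their theorem by a different route. We reduce Dyck edit distance to string edit distance, losing a factor $O(r)$ in the approximation ratio and a factor $\tO(n^{12/r})$ in the running time, for any constant $r$. The earlier reductions of Saha (FOCS'14) and of Kouck\'y and Saks (SODA'23) lose a logarithmic factor in the ratio. Together with an elementary algorithm for strings, which we include with its proof, our reduction gives a constant-factor approximation in $\tO(n^{1.96})$ time. With the algorithm of Andoni and Nosatzki (FOCS'20) in its place, the time drops to $O(n^{1+\epsilon})$ for every fixed $\epsilon>0$.
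\end{abstract}

\section{Introduction}

Correctly nested sequences of parentheses form the Dyck language, the basic model of nested structure in programs and documents. The \emph{Dyck edit distance} $\dyck(x)$ measures how far a sequence $x$ is from this language: it counts the insertions, deletions, and substitutions in a cheapest repair of~$x$. The problem contains string edit distance, which corresponds to the inputs in which all opening parentheses come before all closing ones.

For a sequence of length $n$, the distance can be computed in $O(n^3)$ time by dynamic programming and in truly subcubic time using fast matrix multiplication~\cite{BGSW19}. Faster exact algorithms exist when the distance is at most a small threshold $d$~\cite{BO16,FGKKPS24}; a recent preprint achieves $O(n)+\tO(d^3)$ time~\cite{dG26}.

Approximation in subquadratic time has been approached in two ways. The first is to reduce the problem to string edit distance, which has constant-factor approximations in truly subquadratic time~\cite{CDGKS18} and even in $O(n^{1+\epsilon})$ time~\cite{AN20}. Saha~\cite{Saha14} gave such a reduction, Kouck\'y and Saks~\cite{KS23} found a simple deterministic one, and Das, Gilbert, Hajiaghayi, Kociumaka, and Saha~\cite{DGHKS25} gave a dynamic one. All of them lose a logarithmic factor, and \cite{DGHKS25} lists $O(\log n)$ as the best ratio known in $O(n^{1+\epsilon})$ time.

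The second way is to work with the parenthesis sequence directly. This is how Das, Kociumaka, and Saha~\cite{DKS22} obtained their main theorem, a constant-factor approximation in $\tO(n^{1.971})$ time; we know of no other proof of it. Their argument combines a quadratic-time approximation scheme, an $\tO(nd)$-time approximation for small distances, a triangle inequality for Dyck edit distance, a two-level decomposition of alignments into pairs of windows of varying lengths, and an adaptation of the dense--sparse sampling of~\cite{CDGKS18} to these windows. They also ask whether the loss in the reduction to strings can be made substantially smaller.

\paragraph*{Contributions.}
We show that the first way also leads to a constant factor. This gives a simpler proof of the main theorem of~\cite{DKS22}, with a slightly smaller exponent.

\begin{theorem}\label{thm:main}
There are an absolute constant $C$ and a randomized algorithm that, given a sequence $x$ of $n$ parentheses of any number of types, runs in $\tO(n^{1.96})$ time and outputs an upper bound on $\dyck(x)$. With probability at least $1-n^{-9}$, the output is at most $C\cdot\dyck(x)$.
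\end{theorem}

\begin{itemize}
\item \textbf{A reduction with constant loss.} An $\alpha$-approximation of string edit distance in $O(n^{\gamma})$ time yields a $12r\alpha$-approximation of Dyck edit distance in $\tO(n^{\gamma+12/r})$ time, for every fixed integer $r\ge1$ (Theorem~\ref{thm:reduction}). The reduction rests on three short lemmas. It needs no windows, sampling, or triangle inequality for parenthesis sequences, and it treats small and large distances alike.

\item \textbf{A self-contained proof.} Theorem~\ref{thm:main} follows from the reduction and~\cite{CDGKS18}. Because the overhead of the reduction is so small, a much cruder algorithm for strings is enough. We present one, so the proof of Theorem~\ref{thm:main} assumes nothing beyond textbook material.

\item \textbf{Near-linear time.} Applying the reduction to~\cite{AN20} gives an $O_\epsilon(1)$-approximation in $O(n^{1+\epsilon})$ time (Corollary~\ref{cor:linear}). To our knowledge, this is new.
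\end{itemize}

\paragraph*{Discussion and Open Problems.}
We have chosen all parameters for brevity, and the constant $C$ is large. Since the ratio grows with $r$, it remains open whether a reduction with overhead $n^{o(1)}$ can lose only an absolute constant. We neither use nor reprove the other results of~\cite{DKS22}. In particular, our argument relies on the distinction between opening and closing parentheses, so it does not apply to RNA folding.

\subsection{Technical Overview}

Draw $x$ as a path that goes up at every opening parenthesis and down at every closing one. If the path has no valley, then $x$ is an instance of string edit distance. We reach this case in two steps, passing through strings with at most $m\approx n^{1/r}$ valleys.

\paragraph*{From many valleys to few.}
The reduction of Kouck\'y and Saks~\cite{KS23}, which is the work closest to ours, proceeds in rounds. Each round removes a balanced substring around every peak and adds $O(\dyck(x))$ to the estimate. The logarithmic loss is the number of rounds. We keep this scheme, but we observe that the cost of a round does not depend on how many peaks the removed substrings have. If they may have up to $m$ peaks, then a round divides the number of peaks by $m$, and $r$ rounds suffice (Section~\ref{sec:peel}).

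\paragraph*{From few valleys to none.}
An optimal alignment of a string with a valley falls into three independent parts: an outer part, which is an instance of string edit distance, and two inner parts that meet at a valley. The height difference between the two ends of an inner part is at most the cost of that part. We can therefore round this difference to $O(\log m)$ significant bits at a relative cost of $1/m$. After rounding, only $\tO(m^3)$ cut points are possible, however long the string is, and we try them all by dynamic programming (Section~\ref{sec:few}). Splitting at valleys and bounding height differences by costs are ideas from the exact algorithms of~\cite{BO16,FGKKPS24}. Restricting a dynamic program to few cut points is also the idea behind the approximation schemes of~\cite{Saha17,DKS22}.

\paragraph*{Strings.}
Our algorithm for strings (Sections~\ref{sec:windows} and~\ref{sec:estimate}) is a stripped-down version of known ones, and we claim no new idea there. Windows and the use of the triangle inequality come from~\cite{BEGHS21,CDGKS18}. Comparing through the nearest sampled string, and finding the exceptions with a second sample, follows Andoni~\cite{And20}; see also Gorbachev~\cite{Gor26}. Since $O(n^{1.9})$ time is enough, we can use a single window length, all starting positions, and one fixed grid.

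\section{Preliminaries}\label{sec:prelim}

We write $[i\dd j]$, $(i\dd j]$, $[i\dd j)$, and $(i\dd j)$ for intervals of integers, and $x(i\dd j]$ for the substring $x[i+1]\cdots x[j]$. An \emph{$\alpha$-approximation} of a number $q$ is a value between $q$ and $\alpha q$. The notation $\tO(\cdot)$ hides factors polylogarithmic in $n$.

Let $T$ be the set of opening parentheses. Every $a\in T$ has its own closing parenthesis $\rev a$; these form the set $\rev T$, and $\Sigma=T\cup\rev T$. Operations on single characters take constant time. For $v\in T^\ell$, let $\rev v=\rev{v[\ell]}\cdots\rev{v[1]}$. The Dyck language is the smallest set that contains the empty string, is closed under concatenation, and contains $ay\rev a$ for all $a\in T$ whenever it contains $y$. It is convenient to work with deletions only.

\begin{definition}
An \emph{alignment} of $x\in\Sigma^*$ is a set of disjoint pairs of positions $(p,q)$, each with $p<q$, $x[p]\in T$, and $x[q]=\rev{x[p]}$, in which no two pairs $(p,q)$ and $(p',q')$ \emph{cross}, that is, satisfy $p<p'<q<q'$. Its \emph{cost} is the number of unmatched positions. We denote the minimum cost by $\del(x)$.
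\end{definition}

The Dyck language consists of the strings with an alignment of cost $0$, so $\del(x)$ is the least number of deletions that bring $x$ into this language. Similarly, $\ed(u,v)$ denotes the least number of insertions and deletions that turn a string $u$ into a string $v$. It is a metric, and it equals $|u|+|v|$ minus twice the length of a longest common subsequence.

\begin{definition}
Let $x\in\Sigma^n$. The \emph{height} $h(i)$ of $i\in[0\dd n]$ is the number of opening parentheses in $x(0\dd i]$ minus the number of closing ones. An index $i\in(0\dd n)$ is a \emph{peak} if $x[i]\in T$ and $x[i+1]\in\rev T$, and it is a \emph{valley} if $x[i]\in\rev T$ and $x[i+1]\in T$.
\end{definition}

\begin{fact}\label{fct:basic}
The following hold for all strings over $\Sigma$.
\begin{enumerate}[label=\textup{(\alph*)},noitemsep]
\item\label{it:sub} $\del(uyv)\le\del(uv)+\del(y)$.
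\item\label{it:lip} Inserting or deleting one character changes $\del$ by at most $1$.
\item\label{it:two} $\dyck(x)\le\del(x)\le2\,\dyck(x)$.
\item\label{it:height} $|h(j)-h(i)|\le\del(x(i\dd j])$ for $0\le i\le j\le|x|$.
\item\label{it:ed} A string without valleys has the form $u\rev v$ with $u,v\in T^*$, and $\del(u\rev v)=\ed(u,v)$.
\end{enumerate}
\end{fact}
\begin{proof}
For \ref{it:sub}, take the union of two alignments. For \ref{it:lip}, leave unmatched the inserted character, or the partner (if any) of the deleted one. Thus every edit changes $\del$ by at most $2$, which gives the upper bound in \ref{it:two}; the lower bound holds because deletions are edits. For \ref{it:height}, note that a matched pair contributes $0$ to $h(j)-h(i)$. For \ref{it:ed}, the pairs in an alignment of $u\rev v$ are nested, so alignments correspond to common subsequences of $u$ and $v$.
\end{proof}

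\section{Decomposition into Strings with Few Valleys}\label{sec:peel}

In this section, we partition the input into subsequences with few valleys each. Call a string \emph{height-balanced} if its height is never negative and ends at $0$; the types of the parentheses play no role. Removing height-balanced substrings does not increase the distance, and the removed substrings are cheap to repair separately.

\begin{lemma}\label{lem:peel}
Let $z$ be obtained from $x$ by removing disjoint height-balanced substrings $y_1,\dots,y_\ell$. Then $\del(z)\le\del(x)$ and $\sum_t\del(y_t)\le2\,\del(x)$.
\end{lemma}
\begin{proof}
Fix an optimal alignment of $x$, and let $d_t$ be the number of unmatched positions in $y_t$. We claim that at most $d_t$ positions of $y_t$ are matched outside $y_t$.

Suppose that $c>0$ closing parentheses of $y_t$ are matched outside $y_t$, necessarily to its left. Consider the prefix of $y_t$ that ends with the last of them. As pairs do not cross, every matched opening parenthesis of this prefix has its partner in the prefix. Hence the closing parentheses of the prefix outnumber its matched opening parentheses by at least $c$. Since $y_t$ is height-balanced, the prefix must contain at least $c$ unmatched opening parentheses. Symmetrically, if $c'$ opening parentheses of $y_t$ are matched outside $y_t$, then $y_t$ contains at least $c'$ unmatched closing parentheses. Thus $c+c'\le d_t$, as claimed.

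Now discard every pair that has exactly one end in some $y_t$. The remaining pairs form an alignment of each $y_t$, of cost at most $2d_t$, and an alignment of $z$. In $z$, there were $\del(x)-\sum_td_t$ unmatched positions, and at most $\sum_td_t$ positions have lost their partners. Both bounds follow, the second because $\sum_t d_t\le\del(x)$.
\end{proof}

\begin{proposition}\label{prp:peel}
Given $x\in\Sigma^n$ and positive integers $m,r$ with $m^r\ge n\ge1$, in $O(rn)$ time one can partition $x$ into subsequences, called \emph{pieces}, such that each piece has at most $m$ valleys and
\[\del(x)\le\sum_{\text{pieces }y}\del(y)\le(2r-1)\,\del(x).\]
\end{proposition}
\begin{proof}
Starting from $x$, we perform $r-1$ rounds. In a round, we cut the current string at its $m$th peak, its $2m$th peak, and so on. If the string has $p$ peaks, this gives $\lfloor p/m\rfloor+1$ chunks, each with fewer than $m$ peaks of its own. We scan each chunk with a stack and, ignoring types, pair every closing parenthesis with the latest unpaired opening parenthesis of the chunk, if there is one. The outermost pairs span disjoint height-balanced substrings. We remove these substrings and declare them pieces.

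What remains of a chunk belongs to $\rev T^{\,*}T^*$ and has no peak. The new string therefore has peaks only where the remains of different chunks meet, so it has at most $\lfloor p/m\rfloor$ of them. After $r-1$ rounds, fewer than $n/m^{r-1}\le m$ peaks are left, and we declare the whole remaining string the last piece. Every piece has fewer than $m$ peaks, and hence at most $m$ valleys, because peaks and valleys alternate. Each round takes $O(n)$ time.

The lower bound follows by applying Fact~\ref{fct:basic}\ref{it:sub} to each removal. By Lemma~\ref{lem:peel}, the value of $\del$ on the current string never exceeds $\del(x)$. So the pieces of each round contribute at most $2\,\del(x)$ to the sum, and the last piece contributes at most $\del(x)$.
\end{proof}

\section{Constant-Factor Approximation for Few Valleys}\label{sec:few}

In this section, we fix a string $x\in\Sigma^n$ with at most $m$ valleys, where $m,n\ge1$, and we approximate $\del(x)$ using $\tO(m^{12})$ instances of string edit distance. Write $D(i,j)=\del(x(i\dd j])$.

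\begin{definition}
A \emph{split} of $(i,j)$ is a triple $(a,k,b)$ with $i\le a<k<b\le j$ such that $k$ is a valley, $x(i\dd a]\in T^*$, and $x(b\dd j]\in\rev T^{\,*}$. Its \emph{value} is
\[\del\bigl(x(i\dd a]\,x(b\dd j]\bigr)+D(a,k)+D(k,b).\]
\end{definition}

The string in the first term has no valley. By Fact~\ref{fct:basic}\ref{it:sub}, the value of every split is at least $D(i,j)$.

\begin{lemma}\label{lem:split}
If $(i\dd j)$ contains a valley, then some split of $(i,j)$ has value $D(i,j)$.
\end{lemma}
\begin{proof}
Cut $x(i\dd j]$ at its valleys to write it as $U_1V_1\cdots U_\ell V_\ell$, where $\ell\ge2$, $U_t\in T^*$, $V_t\in\rev T^{\,*}$, and only $U_1$ and $V_\ell$ may be empty. Fix an optimal alignment of $x(i\dd j]$, with positions numbered as in $x$. If some pairs join $U_1$ to $V_\ell$, let $(a,b+1)$ be the innermost of them; otherwise, let $a=i$ and $b=j$. In both cases, no pair has exactly one end in $(a\dd b]$. Let $M$ be the set of pairs inside $(a\dd b]$.

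Let $t$ be the largest index such that a pair of $M$ joins $U_1$ to $V_t$, or $t=1$ if there is no such index. By the choice of $a$ and $b$, we have $t<\ell$. Let $k$ be the valley at the end of $V_t$, so that $(a,k,b)$ is a split. Suppose that some $(p,q)\in M$ has $p\le k<q$. By the maximality of $t$, the position $p$ is not in $U_1$, so it is in one of $U_2,\dots,U_t$. But then $t\ge2$, and $(p,q)$ crosses the pair that joins $U_1$ to $V_t$, a contradiction.

The alignment thus falls apart into alignments of $x(i\dd a]\,x(b\dd j]$, of $x(a\dd k]$, and of $x(k\dd b]$. Hence the value of the split is at most $D(i,j)$.
\end{proof}

Next, we restrict splits to a small set $P$ of cut points. Let
\begin{align*}
G&=\{c\cdot2^t : c\in[-4m\dd4m],\ t\in[0\dd\lfloor\log_2n\rfloor]\},\\
P&=\{0,n\}\cup\{i\in[0\dd n] : h(i)-h(k)\in G\text{ for some valley }k\}.
\end{align*}
As $0\in G$, the set $P$ contains all valleys. The valleys cut $x$ into at most $m+1$ parts, and each part attains any given height at most twice. Therefore, $|P|\le2+2(m+1)\cdot m|G|=\tO(m^3)$.

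\begin{lemma}\label{lem:round}
If $i,j\in P$ and $(i\dd j)$ contains a valley, then $(i,j)$ has a split in $P^3$ of value at most $(1+\frac1m)D(i,j)$.
\end{lemma}
\begin{proof}
First, for every $\delta\in[-n\dd n]$, there is an integer $s$ with $0\le s\le\frac{|\delta|}{2m}$ and $\delta-s\in G$. Indeed, if $|\delta|<2m$, take $s=0$. Otherwise, choose $t\ge0$ with $2m\cdot2^t\le|\delta|<4m\cdot2^t$, and let $\delta-s$ be $\delta$ rounded down to a multiple of $2^t$.

Let $(a,k,b)$ be the split from Lemma~\ref{lem:split}. Let $a'$ be the largest element of $P\cap[i\dd a]$, and let $b'$ be the smallest element of $P\cap[b\dd j]$. Then $(a',k,b')$ is a split in $P^3$. Take $s$ as above for $\delta=h(a)-h(k)$. If $a-s\le i$, then clearly $a-a'\le s$. Otherwise, $x(a-s\dd a]$ consists of opening parentheses, so $h(a-s)-h(k)=\delta-s\in G$. Then $a-s\in P$, and again $a-a'\le s$. By Fact~\ref{fct:basic}\ref{it:height}, we have $|\delta|\le D(a,k)$. Moving right from $b$ also lowers the height by one at each step, so the same argument applies to $b$. We obtain
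\[a-a'\le\frac{D(a,k)}{2m}\qquad\text{and}\qquad b'-b\le\frac{D(k,b)}{2m}.\]
Passing from $(a,k,b)$ to $(a',k,b')$ thus moves at most $D(i,j)/(2m)$ characters from the outer string to the two inner ones. By Fact~\ref{fct:basic}\ref{it:lip}, each of them increases the value by at most $2$.
\end{proof}

Suppose that an oracle returns $\alpha$-approximations of $\ed$. By Fact~\ref{fct:basic}\ref{it:ed}, one call gives an $\alpha$-approximation $\est(y)$ of $\del(y)$ for any string $y$ without valleys. Algorithm~\ref{alg:few} uses these estimates and tries all splits in $P^3$.

\begin{algorithm}[ht]
\lIf{$(i\dd j)$ contains no valley}{\Return{$\est(x(i\dd j])$}}
$f:=\infty$\;
\ForEach{split $(a,k,b)\in P^3$ of $(i,j)$}{
  $f:=\min\bigl(f,\ \est(x(i\dd a]\,x(b\dd j])+F(a,k)+F(k,b)\bigr)$\;
}
\Return{$f$}\;
\caption{The procedure $F(i,j)$, for $i,j\in P$ with $i<j$}\label{alg:few}
\end{algorithm}

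\begin{proposition}\label{prp:few}
The value $F(0,n)$ is a $3\alpha$-approximation of $\del(x)$. It can be computed with $\tO(m^{12})$ oracle calls, each on strings of total length at most $n$, and $\tO(m^{12}n)$ additional time.
\end{proposition}
\begin{proof}
We show by induction on $\nu$ that, if $(i\dd j)$ contains at most $\nu$ valleys, then
\[D(i,j)\le F(i,j)\le\alpha\left(1+\tfrac1m\right)^{\nu}D(i,j).\]
This is clear if there is no valley. Otherwise, for every split $(a,k,b)$, both $(a\dd k)$ and $(k\dd b)$ contain at most $\nu-1$ valleys. The sum that the algorithm forms for this split is therefore an $\alpha(1+\frac1m)^{\nu-1}$-approximation of its value. All values are at least $D(i,j)$, and Lemma~\ref{lem:round} gives the upper bound. For $\nu=m$, the ratio is $\alpha(1+\frac1m)^m<3\alpha$.

We compute $P$ in $O(n+m|G|)$ time by marking the relevant heights in an array, and we memoize the values $F(i,j)$. For each of the $\tO(m^{12})$ quadruples $(i,a,b,j)\in P^4$, we make at most one oracle call, and we spend $O(n)$ time on checking the conditions of a split, writing down the query, and trying all valleys $k$.
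\end{proof}

\section{Constant-Factor Approximation in Subquadratic Time}\label{sec:main}

In this section, we assemble the reduction and then supply the algorithm for strings.

\begin{theorem}\label{thm:reduction}
Let $\gamma\ge1$ and an integer $r\ge1$ be constants. Suppose that, for strings of total length $n$, some $O(n^\gamma)$-time algorithm returns an $\alpha$-approximation of $\ed$ with probability at least $2/3$. Then, for $x\in\Sigma^n$, some $\tO(n^{\gamma+12/r})$-time algorithm returns a $12r\alpha$-approximation of $\dyck(x)$ with probability at least $1-n^{-9}$. If the first algorithm never underestimates, then neither does the second.
\end{theorem}
\begin{proof}
Apply Proposition~\ref{prp:peel} with $m=\lceil n^{1/r}\rceil$, apply Proposition~\ref{prp:few} to each non-empty piece, and return the sum of the results. Answer each oracle call with the median of $O(\log n)$ independent runs of the given algorithm. There are $n^{O(1)}$ calls, so, by the Chernoff and union bounds, all answers are $\alpha$-approximations with probability at least $1-n^{-9}$. In this case, by Fact~\ref{fct:basic}\ref{it:two}, the sum is at least $\del(x)\ge\dyck(x)$ and at most $3\alpha(2r-1)\del(x)\le12r\alpha\,\dyck(x)$. The lower bound uses only that no answer is an underestimate. The lengths of the pieces $y$ add up to $n$, so the running time is $\tO(m^{12}\sum_y|y|^\gamma)=\tO(n^{\gamma+12/r})$.
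\end{proof}

\begin{corollary}\label{cor:linear}
For every fixed $\epsilon>0$, an $O_\epsilon(1)$-approximation of $\dyck(x)$ can be computed in $O(n^{1+\epsilon})$ time with probability at least $1-n^{-9}$.
\end{corollary}
\begin{proof}
For every fixed $\delta>0$, Andoni and Nosatzki~\cite{AN20} give an $O(n^{1+\delta})$-time algorithm that, with probability at least $2/3$, returns an $O_\delta(1)$-approximation of the Levenshtein distance (in which substitutions are allowed) of two length-$n$ strings over any alphabet. Padding the shorter of $u$ and $v$ with a fresh letter, to make the lengths equal, increases $\ed(u,v)$ by $\bigl||u|-|v|\bigr|\le\ed(u,v)$. So twice the Levenshtein distance of the padded strings is a $4$-approximation of $\ed(u,v)$. Now apply Theorem~\ref{thm:reduction} with $\gamma=1+\epsilon/3$ and $r=\lceil36/\epsilon\rceil$.
\end{proof}

Theorem~\ref{thm:main} does not depend on~\cite{AN20}. It needs only the following weak form of the result of~\cite{CDGKS18}.

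\begin{proposition}\label{prp:strings}
There is a randomized algorithm that, given strings $u,v$ of total length $n$, runs in $O(n^{1.9})$ time and outputs an upper bound on $\ed(u,v)$. With probability at least $2/3$, the output is $O(\ed(u,v))$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main} from Proposition~\ref{prp:strings}]
Apply Theorem~\ref{thm:reduction} with $\gamma=1.9$ and $r=200$.
\end{proof}

It remains to prove Proposition~\ref{prp:strings}.

\subsection{Blocks and Windows}\label{sec:windows}

Let $d=\ed(u,v)$ and $w=\lceil n^{1/10}\rceil$. We first run the textbook dynamic program on the entries within distance $n/w$ of the main diagonal~\cite{Ukk85}. An edit sequence of cost at most $n/w$ never leaves this band, so in $O(n^2/w)$ time we either find $d$ or learn that $d>n/w$. We assume the latter from now on.

Append to both strings the same number, at most $w$, of copies of a fresh letter, so that $|u|=Nw$ for a positive integer $N=O(n/w)$. This does not change $d$. The \emph{blocks} are the strings $u_i=u(iw\dd(i+1)w]$ for $i\in[0\dd N)$. The \emph{windows} are the strings $v_j=v(j\dd j^+]$ for $j\in[0\dd|v|]$, where $j^+=\min(j+w,|v|)$. The next lemma shows that we need good estimates of $\ed(u_i,v_j)$ only along one (unknown) monotone sequence of pairs.

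\begin{lemma}\label{lem:path}
There are indices $j_0\le\dots\le j_{N-1}$, depending only on $u$ and $v$, with $\sum_i\ed(u_i,v_{j_i})\le2d$ and the following property. From any table of numbers $c(i,j)\ge\ed(u_i,v_j)$, one can compute in $O(n^2/w)$ time a value $A(c)$ such that $d\le A(c)\le d+\sum_ic(i,j_i)$.
\end{lemma}
\begin{proof}
An optimal edit sequence cuts $v$ at indices $0=j_0\le\dots\le j_N=|v|$ such that the numbers $e_i=\ed(u_i,v(j_i\dd j_{i+1}])$ add up to $d$. Comparing lengths gives $|j_{i+1}-j_i^+|\le|j_{i+1}-j_i-w|\le e_i$. Hence $\ed(u_i,v_{j_i})\le e_i+|j_{i+1}-j_i^+|\le2e_i$.

Consider the graph on $[0\dd N]\times[0\dd|v|]$ with edges $(i,j)\to(i+1,j^+)$ of weight $c(i,j)$ and edges $(i,j)\to(i,j\pm1)$ of weight $1$. Let $A(c)$ be the distance from $(0,0)$ to $(N,|v|)$. We compute it in $O(Nn)$ time by handling $i=0,\dots,N$ in turn, with one increasing and one decreasing sweep over $j$. Along any edge, the quantity $\ed(u(0\dd iw],v(0\dd j])$ grows by at most the weight of that edge, so $A(c)\ge d$. Going from each $(i,j_i)$ through $(i+1,j_i^+)$ to $(i+1,j_{i+1})$ costs at most $c(i,j_i)+e_i$, which gives the upper bound.
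\end{proof}

\subsection{Estimating Distances between Blocks and Windows}\label{sec:estimate}

Group the pairs $(i,j)$ into \emph{cells} according to the value of $(\lfloor i/w^3\rfloor,\lfloor j/w^4\rfloor)$. Each cell has at most $w^7$ pairs. Algorithm~\ref{alg:strings} fills the table $c$ using the triangle inequality and then recomputes some cells exactly.

\begin{algorithm}[ht]
Put each $i\in[0\dd N)$ into $S$ with probability $\rho:=w^{-2}$ and into $S'$ with probability $\rho$, all independently; add $0$ to $S$\;
For each $s\in S\cup S'$, compute the distances from $u_s$ to all blocks and all windows\label{ln:sample}\;
For each $j$, choose $\pi(j)\in S$ that minimizes $\ed(u_{\pi(j)},v_j)$. Call a pair $(i,j)$ \emph{close} if $\ed(u_i,v_j)<\ed(u_{\pi(j)},v_j)$\;
For each pair $(i,j)$, set $c(i,j):=\ed(u_i,u_{\pi(j)})+\ed(u_{\pi(j)},v_j)$\;
\ForEach{cell that contains a close pair $(s,j)$ with $s\in S'$}{
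  \emph{Repair} the cell: set $c(i,j'):=\ed(u_i,v_{j'})$ for all its pairs $(i,j')$\;
}
\Return{$A(c)$}\;
\caption{Approximating $\ed(u,v)$ when it exceeds $n/w$}\label{alg:strings}
\end{algorithm}

\begin{proof}[Proof of Proposition~\ref{prp:strings}]
Note that the set of close pairs is determined by $S$, so it is independent of~$S'$.

\emph{Correctness.} We always have $\ed(u_i,v_j)\le c(i,j)\le4w$, and hence $A(c)\ge d$. If $(i,j)$ is not close, then the triangle inequality gives
\[c(i,j)\le\ed(u_i,v_j)+2\,\ed(u_{\pi(j)},v_j)\le3\,\ed(u_i,v_j).\]
Let $Z$ be the number of pairs $(i,j_i)$ from Lemma~\ref{lem:path} that are close and lie in an unrepaired cell. By that lemma, $A(c)\le7d+4wZ$.

Since the sequence $j_i$ is monotone, the pairs $(i,j_i)$ lie in at most $1+N/w^3+|v|/w^4=O(n/w^4)$ cells. Condition on $S$, and consider a cell in which $t$ of these pairs are close. They have distinct first coordinates, so the cell stays unrepaired with probability at most $(1-\rho)^t$. Its expected contribution to $Z$ is at most $t(1-\rho)^t\le\sum_{\ell\ge1}(1-\rho)^\ell\le w^2$. Therefore, $\E[Z]=O(n/w^2)$ and
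\[\E[A(c)]\le7d+O(n/w)=O(d).\]

\emph{Running time.} The distance between two strings of length at most $w$ takes $O(w^2)$ time to compute. As $\E|S\cup S'|=O(n/w^3)$, Line~\ref{ln:sample} takes $O(n^2/w)$ expected time. The distances found there determine $\pi$, the initial table, and the close pairs $(s,j)$ with $s\in S'$. So everything else, apart from the repairs, takes $O(n^2/w)$ time.

To count the repairs, fix $j$ and sort the blocks by their distance to $v_j$. The $\ell$th block forms a close pair with $j$ only if none of the first $\ell$ blocks has its index in $S$. Hence the expected number of close pairs $(i,j)$ is at most $\sum_{\ell\ge1}(1-\rho)^\ell\le1/\rho$, and the expected number of those with $i\in S'$ is at most $1$. Summing over $j$, we repair $O(n)$ cells in expectation, each in $O(w^7\cdot w^2)$ time. The total expected time is $O(n^2/w+nw^9)=O(n^{1.9})$.

Finally, if the algorithm exceeds six times this bound, we stop it and output $n$, which is at least~$d$. By Markov's inequality, the time limit is exceeded with probability at most $1/6$, and $A(c)>6\,\E[A(c)]$ holds with probability at most $1/6$. The output is thus $O(d)$ with probability at least $2/3$.
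\end{proof}

\end{document}
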